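\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{obs}[thm]{Remark}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\diff}{\mathrm{Diff}^{1+\beta}_0(\A)}
\newcommand{\pr}{\mathrm{pr}_1}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title[Dissipative annular attractors]{A Poincar\'e classification for dissipative annular attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

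\begin{abstract}
Suppose a $C^{1+\beta}$ diffeomorphism of the annulus contracts area on an invariant circloid with irrational rotation number. We prove that the dynamics on the circloid is monotonically semiconjugate to the rotation, by a map which is one-to-one over almost every point. The Jacobian may be arbitrarily close to $1$, and no twist, domination or arithmetic condition is assumed. It follows that the Birkhoff attractor of any dissipative annular diffeomorphism is chaotic, phase-locked or quasi-periodic, and that a dissipative annular diffeomorphism without periodic points is uniquely ergodic.
\end{abstract}

\maketitle

\section{Introduction}\label{s.intro}

Poincar\'e showed that an orientation preserving homeomorphism of the circle either has a periodic orbit or is semiconjugate to an irrational rotation. His theorem describes a periodically forced oscillator as long as the damping is strong enough to produce an attracting invariant circle for the period map. For weaker damping the circle may break. Birkhoff \cite{Bi} found the object which takes its place: a continuum separating the annulus irreducibly, now called a \emph{circloid}, which can carry a whole interval of rotation numbers (see also \cite{LC}). Three regimes are commonly observed in such oscillators, namely phase locking, quasi-periodic motion and chaos. It is natural to ask whether there are others.

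Two of the three regimes are accounted for by the rotation set of the circloid. Barge and Gillette \cite{BG} proved that its rational elements are realized by periodic orbits. When it is a non-trivial interval there is a rotational horseshoe, by work of Passeggi, Potrie and Sambarino \cite{PPS}, and Passeggi and Tal \cite{PT} gave finite conditions which detect this case for Jacobians up to $1$. What remains is the case of a single irrational rotation number, that is, the second half of Poincar\'e's theorem.

Here topology is not enough, and neither is smoothness. Handel \cite{Ha} and Herman \cite{He} constructed $C^\infty$ diffeomorphisms with an invariant pseudo-circle having an irrational rotation number, and Handel's example can be made attracting. No part of such a continuum looks like a circle. The positive results we know of require further hypotheses.

\begin{itemize}
\item \textbf{Domination.} A compact invariant set of a $C^2$ surface diffeomorphism which has a dominated splitting and no periodic points consists of a hyperbolic set and finitely many normally hyperbolic circles (Pujals and Sambarino \cite{PS}). Domination is lost when the circle reaches the point of breaking.
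\item \textbf{Decomposability.} J\"ager and Koropecki \cite{JK} obtained the semiconjugacy for circloids with decomposable boundary. This is a hypothesis on the unknown continuum.
\item \textbf{Strong dissipation.} Crovisier and Pujals \cite{CP} introduced the maps for which typical stable manifolds cross the trapping region, and showed that they have a one-dimensional structure; see also \cite{CPT}. They verified this property near one-dimensional maps, and for H\'enon maps with Jacobian below $1/4$. Work of Crovisier, Kocsard, Koropecki and Pujals on annular maps in this class is announced in \cite{CP,PPS}.
\item \textbf{Polynomial maps.} For dissipative polynomial automorphisms of $\mathbb{C}^2$, Dujardin \cite{Du} proved that an ergodic measure is either approached by periodic points or carried by a periodic circle.
\end{itemize}

In this article we show that contraction of area suffices.

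\subsection{Results.}
Let $\A=\T^1\times\R$, fix $\beta\in(0,1]$, and let $\diff$ be the set of $C^{1+\beta}$ diffeomorphisms of $\A$ isotopic to the identity. The rotation set of a compact invariant set $X$ for a lift $F$ is denoted by $\rho(X,F)$. The two components of the complement of a circloid $\C$ are $\U^+(\C)$ and $\U^-(\C)$.

\begin{thmA}
Let $F$ be a lift of $f\in\diff$, and let $\C$ be an invariant circloid on which $|\det Df|<1$. Assume that $\rho(\C,F)=\{\alpha\}$ with $\alpha$ irrational. Then the following hold.
\begin{enumerate}
\item The continuum $\C$ is decomposable, and there is a continuous surjection $h:\C\to\T^1$ with connected fibers such that $h\circ f=h+\alpha$. The deviations $\pr(F^n(z)-z)-n\alpha$ are uniformly bounded for $n\in\Z$ and $z$ in the lift of $\C$.
\item The fiber $h^{-1}(t)$ is a single point for $t$ in a residual set of full Lebesgue measure. Hence $\C$ carries a unique invariant probability $\mu$, and $(f,\mu)$ is isomorphic to the rotation.
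\item For $\mu$-almost every $x$, one branch of the stable manifold of $x$ lies in $\U^+(\C)$ and the other in $\U^-(\C)$. The Hausdorff dimension of $\C$ is $1$.
\end{enumerate}
\end{thmA}

\begin{obs}
The circloid is not assumed to be attracting or isolated. The examples of Handel and Herman show that the condition on the Jacobian cannot be removed. The semiconjugacy need not be a conjugacy, as one sees from the product of a Denjoy counterexample with a strong contraction.
\end{obs}

Call $f\in\diff$ \emph{dissipative on $E$} if $E$ is a closed essential annulus, $f(E)\subset\mathrm{int}(E)$ and $|\det Df|<1$ on $E$. The attractor $\Lambda=\bigcap_{n\ge0}f^n(E)$ then contains a unique circloid, which we call the \emph{Birkhoff attractor}, as is customary for twist maps.

\begin{thmB}
Let $f\in\diff$ be dissipative on $E$ and have no periodic point in $E$. Then Theorem A applies to its Birkhoff attractor, and $\mu$ is the only invariant probability of $f|_E$. In particular every orbit in $E$ has the same irrational rotation number.
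\end{thmB}

Theorem A also completes the following classification, whose first two cases come from \cite{BG,PPS}. As in \cite{PT}, \emph{rotational chaos} means that some power of $f$ has a topological horseshoe with non-trivial rotation set.

\begin{thmC}
Let $f\in\diff$ be dissipative on $E$, with Birkhoff attractor $\C$. Exactly one of the following holds.
\begin{itemize}
\item $\rho(\C,F)$ is a non-trivial interval, and $f$ has rotational chaos.
\item $\rho(\C,F)$ is a single rational number, realized by a periodic orbit in $\C$.
\item $\rho(\C,F)$ is a single irrational number, and $f|_\C$ is an almost one-to-one monotone extension of the rotation, as in Theorem A.
\end{itemize}
\end{thmC}

\begin{obs}
We do not describe the topology of $\C$ in the rational case. In Theorem B, we do not claim that $h$ extends to the points of $\Lambda\setminus\C$.
\end{obs}

\subsection{The key concept.}
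Dissipation gives almost every point of $\C$ a stable manifold. If one of them crosses from $\U^+(\C)$ to $\U^-(\C)$, it pinches the circloid under iteration, and Theorem A follows quickly. The obstacle is a \emph{captive branch}: a half of a stable manifold which stays inside the continuum.

We exclude captive branches in three steps. A length--area argument shows that such a branch cannot be part of a thin loop. Hence, in the universal cover, it is bounded and does not return to its base point. Its limit set then contains a strictly smaller captive branch. Finally, captive branches have a definite size, so there is a smallest one, which is absurd.

\subsection{Organization of the paper}
Section \ref{s.prelim} contains the background. Captive branches are studied in Section \ref{s.captive}. Theorem A is proved in Section \ref{s.A}, and Theorems B and C in Section \ref{s.BC}. Section \ref{s.appl} gives applications.

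\section{Topological and Dynamical preliminaries}\label{s.prelim}

\subsection{Topological Preliminaries}
Let $\pi:\R^2\to\A$ be the covering map and $T(x,y)=(x+1,y)$. We write $\tilde Z=\pi^{-1}(Z)$, and $\pr$ for the first coordinate. The \emph{width} of a continuum $K\subset\R^2$ is the length of $\pr(K)$.

An \emph{annular continuum} is a continuum $X\subset\A$ whose complement has exactly two components $\U^+(X)$ and $\U^-(X)$, each a neighborhood of one end. It has arbitrarily small neighborhoods which are closed annuli. A \emph{circloid} is an annular continuum containing no other one. A continuum is \emph{decomposable} if it is the union of two proper subcontinua or, equivalently, if some proper subcontinuum has non-empty relative interior.

Let $X$ be an annular continuum with empty interior, and write $\U^\pm=\U^\pm(X)$. We use three elementary facts.
\begin{itemize}
\item[(T1)] The set $\overline{\U^+}\cap\overline{\U^-}$ is the only circloid in $X$ (see \cite{Ja}). It is the boundary of both of its complementary components, and no proper subcontinuum of it is essential.
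\item[(T2)] The intersection of two continua in $\tilde X$ is connected. Otherwise their union has a bounded complementary component, which misses $\tilde\U^\pm$ and so lies in $\tilde X$.
\item[(T3)] If a continuum $Z\subset\R^2$ meets both $\tilde\U^+$ and $\tilde\U^-$, there is a compact interval $I$ such that every continuum $K\subset\tilde X$ with $\pr(K)\supset I$ meets $Z$. Indeed, join $Z$ to the two ends by paths in $\tilde\U^\pm$ which are eventually vertical.
\end{itemize}

\subsection{Dynamical Preliminaries}

\subsubsection{Rotation sets.}
For a compact invariant set $X$, the set $\rho(X,F)$ consists of the limits of $\pr(F^{n_i}(z_i)-z_i)/n_i$ with $z_i\in\tilde X$ and $n_i\to\infty$. If $X$ is a continuum, it is a compact interval.

\begin{thm}\label{t.known}
Let $F$ lift a homeomorphism $f$ of $\A$ isotopic to the identity, and let $\C$ be an invariant circloid with empty interior.
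\begin{itemize}
\item[(a)] \cite{BG} Every rational number in $\rho(\C,F)$ is the rotation number of a periodic orbit in $\C$.
\item[(b)] \cite{JK} If $\C$ is decomposable and $\rho(\C,F)=\{\alpha\}$ is irrational, there is a continuous surjection $h:\C\to\T^1$ with connected fibers such that $h\circ f=h+\alpha$.
\end{itemize}
\end{thm}

\subsubsection{Standing assumptions.}
Until the end of Section \ref{s.captive}, $f\in\diff$ and $X$ is an invariant annular continuum \emph{without periodic points} on which $|\det Df|<1$. Then $X$ has zero area, hence empty interior. Fix $b<1$ and a closed annulus $E$, containing $X$ in its interior, such that $|\det Df|\le b$ on $E$. The sets $E_n=\bigcap_{k=0}^nf^k(E)$ satisfy
\begin{equation}\label{e.area}
E_{n+1}=E\cap f(E_n),\qquad \mathrm{area}(E_n)\le b^n\,\mathrm{area}(E).
\end{equation}
Fix also $\kappa\in(\frac1{1+\beta},1)$, and put $\lambda=b^\kappa$. Measures are probabilities.

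\begin{lemma}\label{l.exponents}
The Lyapunov exponents of every ergodic measure on $X$ satisfy $\chi^-\le\log b$ and $\chi^+=0$. Consequently $h_{\mathrm{top}}(f|_X)=0$ and $\frac1n\log\max_X\|Df^n\|\to0$.
\end{lemma}

\begin{proof}
We have $\chi^-+\chi^+\le\log b$. If $\chi^+<0$, the measure sits on a periodic sink \cite{Ka}. If $\chi^+>0$, it is hyperbolic and has no atoms. By Katok's theory there are then arbitrarily small discs of positive measure bounded by arcs of stable and unstable manifolds of periodic points (see \cite[Section 2]{BCS}). The continuum $X$ meets the boundary of such a disc. Being closed and invariant, it contains a periodic point, which is a contradiction.

The last two claims follow from Ruelle's inequality and from the semi-uniform subadditive ergodic theorem \cite{Sc}.
\end{proof}

\subsubsection{Stable manifolds.}
Let $W^s(x)$ be the set of points $y$ such that $d(f^n(x),f^n(y))$ tends to $0$ exponentially. Two such sets are equal or disjoint. For $x\in X$ and $n\ge1$ we have $f^n(x)\notin W^s(x)$, since otherwise the orbit of $x$ converges to a periodic orbit. By Poincar\'e recurrence, every $W^s(x)$ is therefore a null set for every invariant measure on $X$.

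Let $\mu$ be ergodic on $X$. Since $e^{\chi^-}<\lambda<1=e^{\chi^+}$, the stable manifold theorem \cite{Ru,BP} gives the following for $\mu$-almost every $x$.
\begin{itemize}
\item[(S1)] $W^s(x)$ is an injectively immersed $C^{1+\beta}$ line. A set $A\ni x$ lies in a compact arc of it if and only if $\diam f^n(A)=O(\lambda^n)$.
\item[(S2)] Given $\varepsilon>0$, there is a measurable function $\delta$ with values in $(0,1]$ and $\delta(f^{\pm1}(x))\ge e^{-\varepsilon}\delta(x)$, as follows. Let $W^s_{\mathrm{loc}}(x)$ be the arc of $W^s(x)$ extending for a length $\delta(x)$ on each side of $x$. Its tangent direction varies by less than $1/100$, and $f^n$ multiplies the length of its subarcs by at most $\delta(x)^{-1}\lambda^n$.
\item[(S3)] On compact sets of measure arbitrarily close to $1$, the arcs $W^s_{\mathrm{loc}}(x)$ vary continuously in the $C^1$ topology.
\end{itemize}

\begin{lemma}\label{l.strips}
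For $\mu$-almost every $y$ there is an arc $\ell(y)\subset W^s(y)$, with $y$ in its interior, having the following property. Let $Z$ be a connected set with $y\in\overline Z$, which misses $W^s(y')$ for $\mu$-almost every $y'$. Then either $Z\subset\ell(y)$, or $\overline Z$ contains one of the two halves of $\ell(y)$. The same holds for lifts to $\R^2$.
\end{lemma}

\begin{proof}
By (S3), almost all of $X$ is covered by countably many compact sets $P$ of the following kind. The set $P$ lies inside a small rectangle, and for $y\in P$ the curve $W^s_{\mathrm{loc}}(y)$ contains a graph $\ell(y)\ni y$, crossing the rectangle from bottom to top and depending continuously on $y$. By (S1), two of these graphs are equal or disjoint. They are thus linearly ordered, and each has measure zero. So for almost every $y\in P$, the graphs in any one-sided neighborhood of $\ell(y)$ have positive total measure. Given $Z$, we can then choose graphs $\ell_i^-$ and $\ell_i^+$ which miss $Z$ and converge to $\ell(y)$ from the left and from the right.

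Suppose each half of $\ell(y)$ has a point outside $\overline Z$. Take short horizontal segments through these two points which miss $Z$. For large $i$, these segments and $\ell_i^\pm$ bound a disc containing $y$ in its interior. Its boundary misses $Z$, so it contains $Z$. Letting $i\to\infty$ gives $Z\subset\ell(y)$.
\end{proof}

\section{Results on Stable Branches in Annular Continua}\label{s.captive}

The goal of this section is the following result.

\begin{thm}\label{t.escape}
Let $\mu$ be an ergodic measure on $X$. For $\mu$-almost every $x$, no non-degenerate arc of $W^s(x)$ having $x$ as an endpoint is contained in $X$.
\end{thm}

Let $\xi=(x,e)$, where $e$ is a unit vector tangent to $W^s(x)$ at $x$. The \emph{branch} $\Gamma(\xi)$ is the closed half of $W^s(x)$ leaving $x$ in the direction $e$. The normalized derivative acts on such pairs, and $\Gamma(f\xi)=f(\Gamma(\xi))$. An ergodic measure for this action is \emph{captive} if $x\in X$ and $\Gamma(\xi)\subset X$ almost surely.

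From now on in this section we work in $\R^2$ with a lift $F$. We use the same letters for lifted points and branches. Measures live on configurations of points and sets taken modulo the simultaneous action of $T$.

\begin{lemma}\label{l.whole}
Consider an ergodic measure on pairs $(K,y)$, where $K\subset\tilde X$ is closed and $y\in K$. Assume that, with positive probability, $K$ contains a non-degenerate initial arc of a branch at $y$. Then the measure lifts to an ergodic measure on triples $(K,y,e)$ such that $\Gamma(y,e)\subset K$ almost surely. In particular the law of $(y,e)$ is captive.
\end{lemma}

\begin{proof}
Give both choices of $e$ weight $1/2$. The triples for which $K$ contains a non-degenerate initial arc of $\Gamma(y,e)$ form an invariant set of positive measure. Take an ergodic component carried by this set. If the largest such arc is not the whole branch, its length is finite and positive, and tends to $0$ along the forward orbit of the triple. By Poincar\'e recurrence this has probability zero.
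\end{proof}

Taking $K=\tilde X$, we see that Theorem \ref{t.escape} amounts to the absence of captive measures.

\subsection{Thin loops}
Fix a captive measure. Choose $\theta<1$ with $\theta>\max(\lambda,\sqrt b)$, and take $\varepsilon$ in (S2) with $\theta e^{2\varepsilon}<1$. Let $L\ge2$ be a Lipschitz constant for $F^{\pm1}$ on a horizontal strip containing $\tilde E\cup F(\tilde E)$. Let $I(\xi)$ be the initial arc of $\Gamma(\xi)$ of length $\delta(x)$. Given $\xi$, put
\[
x_j=F^j(x),\qquad \Gamma_j=\Gamma(F^j\xi),\qquad I_j=I(F^j\xi).
\]

The next lemma is the heart of the proof. Consider a loop which runs along $I_0$ and is closed by a short arc. Iteration could make that arc long. But the area inside the loop decreases exponentially, so we can replace the arc by a new short one at every step.

\begin{lemma}\label{l.loop}
For every $d\in(0,1)$ there are $\eta>0$ and a sequence $r_j\to0$ with the following property. Let $\delta(x)\ge d$ and $N\in\N$. Let $J=\gamma\cup c$ be a Jordan curve made of two arcs with the same endpoints, such that:
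\begin{itemize}
\item[(a)] $c\subset\overline B(x,\eta)$, and $\gamma$ consists of an arc of $\Gamma_0$ going from a point of $I_0$ to a point outside $I_0$, followed by an arc $\gamma'$, possibly empty;
\item[(b)] for $0\le j\le N$, the set $F^j(\gamma)$ lies in the $\eta$-neighborhood of $\tilde X$, and $F^j(\gamma')\cap I_j=\emptyset$.
\end{itemize}
Then $F^j(\gamma)\setminus I_j$ meets $\overline B(x_j,r_j)$ for every $0\le j\le N$.
\end{lemma}

\begin{proof}
Put $C_0=3L/(\theta-\lambda)$ and $s_j=C_0\,a\,d^{-1}(\theta e^{\varepsilon})^j$, where $a>0$ is a small constant. We have $\delta(x_j)\ge de^{-\varepsilon j}$ and $\theta e^{2\varepsilon}<1$. So we can choose $a$, depending only on $d$, such that
\begin{equation}\label{e.small}
100L^2(s_j+a\theta^j)\le\min\bigl(\delta(x_j),\delta(x_{j+1})\bigr)\quad\text{for all }j\ge0,
\end{equation}
and such that the $2La$-neighborhood of $\tilde X$ lies in $\tilde E$. Choose $n$ with $b^n\,\mathrm{area}(E)\le a^2$. Choose $\eta\le a/2$ so that $F^{-k}$ sends the closed $\eta$-neighborhood of $\tilde X$ into $\tilde E$ for $0\le k\le n$. Note that a Jordan curve in $\tilde E$ has its inside in $\tilde E$.

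For $0\le j\le N$ we construct Jordan curves $J_j=\gamma_j\cup c_j$ such that:
\begin{itemize}
\item[(i)] $\gamma_j$ is a subarc of $F^j(\gamma)$, going from $z_j\in I_j$ to $w_j\notin I_j$;
\item[(ii)] $c_j\subset\overline B(z_j,a\theta^j)$;
\item[(iii)] the inside $D_j$ of $J_j$ is contained in $\tilde E_{n+j}$;
\item[(iv)] the arc of $\Gamma_j$ from $x_j$ to $z_j$ has length at most $s_j$.
\end{itemize}
The point $w_j$ then proves the lemma, with $r_j=s_j+a\theta^j$. Start with $J_0=J$; property (iii) holds because $F^{-k}(J)\subset\tilde E$ for $0\le k\le n$.

Suppose $J_j$ is constructed and $j<N$. By (b), the arc $\gamma_j$ can leave $I_j$ only through its far end, so it contains the whole part of $I_j$ beyond $z_j$. By (b) and \eqref{e.small}, the set $F(\gamma_j)\cap I_{j+1}$ is an arc which starts at $F(z_j)$ and has length greater than $10La\theta^j$.

For $La\theta^j<r<2La\theta^j$, let $S_r$ be the circle of radius $r$ about $F(z_j)$. It misses $F(c_j)$. By (S2), it meets the arc $F(\gamma_j)\cap I_{j+1}$ exactly once, and transversally.

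We have $F(J_j)\subset\tilde E$, so $F(D_j)\subset\tilde E_{n+j+1}$. The discs bounded by the $S_r$ project injectively to $\A$. By \eqref{e.area} and Fubini's theorem, there is an $r$ such that
\[
\mathrm{length}\bigl(S_r\cap F(D_j)\bigr)\le\frac{a^2b^{j+1}}{La\theta^j}\le a\theta^{j+1}.
\]
Let $z_{j+1}$ be the point where this circle meets $F(\gamma_j)\cap I_{j+1}$. By transversality, $S_r$ enters $F(D_j)$ on one side of $z_{j+1}$. Let $c_{j+1}$ be the closure of the corresponding component of $S_r\cap F(D_j)$, and let $w_{j+1}$ be its other endpoint. This arc is shorter than $S_r$, so $w_{j+1}\ne z_{j+1}$. Hence $w_{j+1}\in F(\gamma_j)\setminus I_{j+1}$.

Let $\gamma_{j+1}$ be the subarc of $F(\gamma_j)$ from $z_{j+1}$ to $w_{j+1}$. Since $c_{j+1}$ is a cross-cut of $F(D_j)$, the curve $J_{j+1}$ bounds a disc contained in $F(D_j)$. This gives (i), (ii) and (iii).

It remains to check (iv). For $i\ge1$, the arc from $F(z_{i-1})$ to $z_i$ lies in $I_i$ and has length at most $3La\theta^{i-1}$. The same bound holds for $i=0$ and the arc from $x_0$ to $z_0$. The arc from $x_{j+1}$ to $z_{j+1}$ is the union of the images of these arcs. By (S2) its length is at most
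\[
\sum_{i=0}^{j+1}d^{-1}e^{\varepsilon i}\lambda^{j+1-i}\,3La\theta^{i-1}\le s_{j+1}.\qedhere
\]
\end{proof}

\subsection{The shape of a captive branch}

\begin{prop}\label{p.noreturn}
For a captive measure, $\dist\bigl(x,\Gamma(\xi)\setminus I(\xi)\bigr)>0$ almost surely.
\end{prop}

\begin{proof}
Suppose the distance is zero, and let $\eta$ be given by Lemma \ref{l.loop} for some $d\le\delta(x)$. Take a closed disc $B$ about $x$ of radius less than $\min(\eta,\delta(x)/2)$. Let $z$ be the point where $I_0$ leaves $B$, and let $w$ be the first later point of $\Gamma_0$ in $B$. The arc $\gamma\subset\Gamma_0$ from $z$ to $w$ and the chord $c=[w,z]$ form a Jordan curve. It satisfies the hypotheses of Lemma \ref{l.loop} for every $N$, with $\gamma'=\emptyset$.

Hence $F^j(\gamma)\not\subset I_j$ for all $j$. But the arc of $\Gamma_j$ from $x_j$ to $F^j(w)$ has length $O(\lambda^j)$, while $I_j$ has length at least $de^{-\varepsilon j}$. This is a contradiction.
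\end{proof}

This proposition concerns the lifted branch. It does not prevent the branch from returning after going around the annulus. To control that possibility we compare two neighboring branches.

\begin{prop}\label{p.bounded}
For a captive measure, $\Gamma(\xi)$ is almost surely bounded in $\R^2$.
\end{prop}

\begin{proof}
Being unbounded to the right is an invariant property, and so is being unbounded to the left. By ergodicity and symmetry, we may assume for a contradiction that almost every branch is unbounded to the right.

By Proposition \ref{p.noreturn}, there are $d>0$, a number $\eta'<\min(\eta,d/2)$, with $\eta$ as in Lemma \ref{l.loop}, and a $T$-invariant set $P$ of positive measure on which
\[
\delta(x)\ge d,\qquad \dist\bigl(x,\Gamma(\xi)\setminus I(\xi)\bigr)>\eta'.
\]
For two lifted pairs $\xi=(x,e)$ and $\xi'=(x',e')$, put
\[
\Delta(\xi,\xi')=\dist\bigl(x,\ (\Gamma(\xi)\setminus I(\xi))\cup\Gamma(\xi')\bigr).
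\]

\smallskip\noindent\emph{Claim. If $\xi,\xi'\in P$ lie on different stable manifolds and $|x-x'|<\eta'$, then $\Delta(F^j\xi,F^j\xi')\le r_j$ for all $j\ge0$.}
\smallskip

Fix $N$, and let $B=\overline B(x,\eta')$. Let $B'$ be a closed disc of radius $\tau$ centered at a point of the lifted circloid of $X$, where $2L^N\tau<\eta$. By (T1) and (T3), both branches meet $T^k(B')$ for all large $k$. As $F$ has bounded displacement on $\tilde E$, we can take $k$ so large that $F^j(T^kB')$ misses $\overline B(x_j,1+r_j)$ for $0\le j\le N$.

Let $w$ and $w'$ be the first points of $\Gamma(\xi)$ and $\Gamma(\xi')$ in $T^k(B')$. Let $z$ be the point where $I_0$ leaves $B$. Let $z'$ be the last point of $\Gamma(\xi')$ in $B$ before $w'$. Define $\gamma$ by following $\Gamma(\xi)$ from $z$ to $w$, then the chord $[w,w']$, then $\Gamma(\xi')$ back from $w'$ to $z'$. Let $\gamma'$ be the part of $\gamma$ from $w$ on, and let $c=[z',z]$.

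Then $\gamma\cup c$ is a Jordan curve satisfying (a) and (b). Lemma \ref{l.loop} gives, for each $j\le N$, a point of $F^j(\gamma)\setminus I_j$ within distance $r_j$ of $x_j$. It does not belong to $F^j([w,w'])$. Since $N$ is arbitrary, the claim follows.

\smallskip
The action of $F\times F$ on pairs $(\xi,\xi')$ modulo $T$ is a $\Z$-extension of the product of the captive measure with itself. Its cocycle is the difference of the integer displacements of the two points. This cocycle is bounded, and it has zero mean on almost every ergodic component of the product, because both marginals of such a component equal the captive measure. By Atkinson's theorem \cite{At}, the extension is conservative.

The claim therefore implies that $\Delta(\xi,\xi')=0$ for almost all $\xi,\xi'\in P$ with $|x-x'|<\eta'$. By the choice of $P$, this means that $x\in\overline{\Gamma(\xi')}$.

Now fix a typical $\xi'\in P$. Stable manifolds are null sets, so $x'$ is accumulated by such points $x$ which do not lie on $I(\xi')$. These points belong to the closure of $\Gamma(\xi')\setminus I(\xi')$, and hence so does $x'$. This contradicts $\xi'\in P$.
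\end{proof}

For a captive measure, let $Y(\xi)=\overline{\Gamma(\xi)}$, and let $\Omega(\xi)$ be the set of accumulation points of the branch as its parameter tends to infinity. By the last two propositions, both sets are almost surely continua, and
\begin{equation}\label{e.strict}
\Omega(\xi)\subset Y(\xi)\setminus\{x\}.
\end{equation}

\subsection{Captive branches have a definite size}
The constants in (S2) depend on the measure, and we need a bound which does not. The proof is an elementary form of the reparametrization method of Yomdin \cite{Yo}, in the spirit of Burguet's geometric times \cite{Bu}. Lemma \ref{l.exponents} allows us to use it in low regularity.

\begin{lemma}\label{l.size}
There are $\varrho,C,p_0>0$ such that, for every captive measure, the following holds with probability at least $p_0$. The set $Y(\xi)$ contains a continuum $A$ with
\begin{equation}\label{e.large}
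x\in A,\qquad \diam A\ge\varrho,\qquad \diam F^n(A)\le C\lambda^n\ \text{ for all }n\ge0.
\end{equation}
\end{lemma}

\begin{proof}
Since $\kappa(1+\beta)>1$, Lemma \ref{l.exponents} gives $N$ such that $2\|DF^N\|\le b^{-N(\kappa(1+\beta)-1)}$ on $\tilde X$. Put $G=F^{-N}$ and $\mathcal J=|\det DG|$. On $\tilde X$ we have $\mathcal J\ge b^{-N}$ and
\[
2\|DG\|=2\mathcal J\,\|DF^N\circ G\|\le \mathcal J^{\kappa(1+\beta)}.
\]

Call a curve $\psi:[0,1]\to\tilde X$ \emph{tame} if its diameter and the $\beta$-H\"older constant of $\psi'$ are both at most $\varrho$. Then $|\psi'|\le2\varrho$. The H\"older constant of $(G\circ\psi)'$ is at most $\|DG(\psi(0))\|\varrho+O(\varrho^{1+\beta})$. If $\varrho$ is small enough, it is thus at most $\mathcal J(\psi(0))^{\kappa(1+\beta)}\varrho$. Replacing $t$ by $t/M$ divides this constant by $M^{1+\beta}$. Let $M_*$ be the larger of $\max_{\tilde X}\mathcal J^\kappa$ and $2\max_{\tilde X}\|DG\|$.

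Given a typical $\xi$, let $\psi_0$ be a tame parametrization of a short initial arc of $I(\xi)$, with $\psi_0(0)=x$, $\psi_0'(0)\neq0$ and $|\psi_0'|\le2\varrho\,\delta(x)$. Given a tame curve $\psi_{k-1}$, consider
\[
\varphi_k(t)=G\bigl(\psi_{k-1}(t/M)\bigr),\qquad M=\mathcal J(\psi_{k-1}(0))^\kappa\ge\lambda^{-N}.
\]
If $\varphi_k$ has diameter at most $\varrho$, put $\psi_k=\varphi_k$. Otherwise call $k$ a \emph{large time}, and put $\psi_k(t)=G(\psi_{k-1}(t/M_*))$. In both cases $\psi_k$ is tame.

Let $m$ be the number of large times up to $n$. Since $\chi^+=0$, we have $|DG^n(x)e|=e^{o(n)}|\det DG^n(x)|$. Therefore
\[
2\varrho\ge|\psi_n'(0)|\ge e^{o(n)}\,|\det DG^n(x)|^{1-\kappa}M_*^{-m}\ge e^{o(n)}\,b^{-(1-\kappa)Nn}M_*^{-m}.
\]
So the large times have lower density at least $p_0=(1-\kappa)N|\log b|/\log M_*$.

At a large time $k$, let $A$ be the image of $\varphi_k$. It is an initial arc of $\Gamma(G^k\xi)$ of diameter greater than $\varrho$. For $1\le j\le k$ we have $F^{jN}(A)\subset\psi_{k-j}([0,\lambda^{jN}])$, so this arc has length at most $2\varrho\lambda^{jN}$. The same bound holds for $j>k$, by (S2) and the choice of $\psi_0$. Thus $A$ satisfies \eqref{e.large} at $G^k\xi$, with a constant $C$ depending only on $\varrho$, $N$, $\lambda$ and $L$. Birkhoff's ergodic theorem for $G$ concludes the proof.
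\end{proof}

\subsection{Proof of Theorem \ref{t.escape}}
Assume that captive measures exist. Consider ergodic measures on the space of subcontinua of $\tilde X$ modulo $T$. Write $m'\preccurlyeq m$ if there is an invariant measure on pairs $(K,K')$, with marginals $m$ and $m'$, such that $K'\subset K$ almost surely. Gluing two such measures along their common marginal shows that this relation is transitive. Put
\[
\Phi(m)=\int s(K)\,dm(K),\qquad s(K)=\arctan\int_{\R^2}e^{-\dist(z,K)}\,dz.
\]
The function $s$ is bounded, $T$-invariant and strictly increasing under inclusion, so $\Phi$ is monotone. Let $\mathcal H$ be the set of laws of $Y(\xi)$ for captive measures.

\medskip\noindent\textbf{Step 1.} \emph{For every $m\in\mathcal H$ there is $m'\in\mathcal H$ with $m'\preccurlyeq m$ and $\Phi(m')<\Phi(m)$.}

Let $\omega$ be the law of $\Omega(\xi)$. By \eqref{e.strict}, $\omega\preccurlyeq m$ and $\Phi(\omega)<\Phi(m)$. The Krylov--Bogolyubov argument gives an invariant measure on pairs $(K,y)$, with $y\in K$, whose first marginal is $\omega$. The averages involved are tight because $K$ is compact and its law is fixed. Passing to a component, we may assume this measure is ergodic. The law of $\pi(y)$ is then an ergodic measure $\nu$ on $X$.

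Take a typical pair, and write $K=\Omega(\xi)$. Let $Z$ be any tail of the branch $\Gamma(\xi)$. It is connected and $y\in\overline Z$. It lies in a single stable manifold, so it misses the stable manifold of $\nu$-almost every point. It is not contained in $\ell(y)$: otherwise, by (S1), the whole branch would lie in a compact arc of $W^s(x)$.

By Lemma \ref{l.strips}, $\overline Z$ contains a half of $\ell(y)$. The closures of the tails decrease to $K$, so $K$ also contains a half of $\ell(y)$. Lemma \ref{l.whole} now gives $m'\in\mathcal H$ with $m'\preccurlyeq\omega$.

\medskip\noindent\textbf{Step 2.} \emph{Every sequence $m_1\succcurlyeq m_2\succcurlyeq\cdots$ in $\mathcal H$ has a lower bound in $\mathcal H$.}

By gluing, and then taking an ergodic component, we get an ergodic measure $Q$ on sequences $K_1\supset K_2\supset\cdots$ such that $K_i$ has law $m_i$. Each $K_n$ is distributed as $Y(\xi)$ for some captive measure. Adding the base point of $\xi$, we get an invariant measure $P_n$ on pairs $((K_i)_i,y)$, with $y\in K_n$, whose first marginal is $Q$.

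Let $\mathcal Z_i$ be the set of pairs such that $K_i$ contains a continuum satisfying \eqref{e.large} at the point $y$. These sets are closed and decreasing. By Lemma \ref{l.size}, $P_n(\mathcal Z_i)\ge p_0$ for $n\ge i$. The sequence $(P_n)$ is tight, so it has a limit point $P$. This measure is invariant, its first marginal is $Q$, and $P(\bigcap_i\mathcal Z_i)\ge p_0$. Moreover $y\in K_\infty=\bigcap_iK_i$ almost surely.

Take an ergodic component of $P$ which gives positive measure to $\bigcap_i\mathcal Z_i$. Since $Q$ is ergodic, we may assume that its first marginal is still $Q$. On $\bigcap_i\mathcal Z_i$, compactness shows that $K_\infty$ contains a continuum $A$ satisfying \eqref{e.large} at $y$. By (S1), $A$ is almost surely a non-degenerate arc of $W^s(y)$ containing $y$. Lemma \ref{l.whole}, applied to $(K_\infty,y)$, gives an element of $\mathcal H$ below every $m_i$.

\medskip\noindent\textbf{Conclusion.} Start with any $m_1\in\mathcal H$. Choose inductively $m_{i+1}\preccurlyeq m_i$ in $\mathcal H$ such that
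\[
\Phi(m_{i+1})\le\inf\{\Phi(m):m\in\mathcal H,\ m\preccurlyeq m_i\}+1/i.
\]
Let $m_\infty$ be a lower bound given by Step 2. Every $m'\preccurlyeq m_\infty$ in $\mathcal H$ satisfies
\[
\Phi(m')\ge\Phi(m_{i+1})-1/i\ge\Phi(m_\infty)-1/i
\]
for all $i$. This contradicts Step 1. \qed

\section{Proof of Theorem A}\label{s.A}

Since $\alpha$ is irrational, $\C$ has no periodic points. The previous sections therefore apply to $X=\C$. Write $\U^\pm=\U^\pm(\C)$, and let $\mu$ be any ergodic measure on $\C$.

\begin{lemma}\label{l.cross}
For $\mu$-almost every $x$, the curve $W^s(x)$ meets both $\U^+$ and $\U^-$.
\end{lemma}

\begin{proof}
Missing $\U^-$ is an invariant property. Suppose it holds for almost every stable manifold. Apply Lemma \ref{l.strips} to $Z=\U^-$, whose boundary is $\C$. For almost every $y$, a half of $\ell(y)$ lies in $\overline{\U^-}\setminus\U^-=\C$. This contradicts Theorem \ref{t.escape}. The same argument applies to $\U^+$.
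\end{proof}

Following \cite{JP}, a \emph{compact generator} of $\C$ is a continuum in $\R^2$ which projects onto $\C$.

\begin{prop}\label{p.generator}
The circloid $\C$ has a compact generator.
\end{prop}

\begin{proof}
By Lemma \ref{l.cross} there is an arc $\sigma\subset\R^2$ which meets $\tilde\U^+$ and $\tilde\U^-$, and such that $\diam F^n(\sigma)\to0$. By (T3) there is $w\in\N$ with the following property. For every integer $m\ge0$, a continuum in $\tilde\C$ of width at least $w+m$ meets $T^p\sigma$ and $T^{p+m+1}\sigma$ for some $p\in\Z$.

Let $\mathcal X$ be the set of continua $K\subset\tilde\C$ with $\pr(K)=[0,w]$. It is compact, and it is non-empty because $\tilde\C$ separates the plane. We claim that for some $K\in\mathcal X$ the widths of $F^n(K)$, $n\ge0$, are bounded.

Suppose not, and put $m=2w+3$. For each $K\in\mathcal X$ there is $n$ such that $F^n(K)$ has width greater than $w+m$, and the same holds for nearby continua. Then $F^n(K)$ meets two translates of $\sigma$ which differ by $T^{m+1}$. Hence $F^{n+j}(K)$ has width at least $m$ for every $j$ with $\diam F^j(\sigma)\le1$.

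By compactness, there is $N$ such that $F^N(K)$ has width at least $m$ for every $K\in\mathcal X$. Thus $F^N(K)$ contains integer translates of two elements of $\mathcal X$, lying at distance at least $1$ from each other. Iterating, we find $2^n$ points in a fixed element of $\mathcal X$ whose $F^N$-orbits are pairwise $1$-separated within $n$ steps. Since $\pi$ is a local isometry, $h_{\mathrm{top}}(f|_\C)\ge(\log2)/N$. This contradicts Lemma \ref{l.exponents} and proves the claim.

Let $K$ be given by the claim. It meets $T^p\sigma$ and $T^{p+1}\sigma$ for some $p$. So $F^n(K)$ contains points $u_n$ and $v_n$ with $|v_n-T(u_n)|\to0$. After integer translations, a subsequence of $F^n(K)$ converges to a continuum in $\tilde\C$ which contains a point and its image under $T$. The projection of this continuum is essential, so it equals $\C$ by (T1).
\end{proof}

\begin{lemma}\label{l.decomp}
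The circloid $\C$ is decomposable.
\end{lemma}

\begin{proof}
By Zorn's lemma there is a minimal compact generator $B$. Then $F(B)$ is also a minimal one. The translates of either set cover $\tilde\C$. By Baire's theorem, $F(B)$ has non-empty interior in $\tilde\C$, and so does $B'=F(B)\cap T^k(B)$ for some $k\in\Z$.

By (T2), $B'$ is a continuum. If $\C$ were indecomposable, we would have $\pi(B')=\C$. Minimality would give $F(B)=B'=T^k(B)$, and hence $\alpha=k$, which is false.
\end{proof}

\begin{proof}[End of the proof of Theorem A]
Theorem \ref{t.known}(b) provides the map $h$. It extends to an annular neighborhood of $\C$, so it has a lift $H:\tilde\C\to\R$. The set $\tilde\C$ is connected, so there are integers $k,m$ with $H\circ T=H+k$ and $H\circ F=H+\alpha+m$. Since $H-k\,\pr$ is bounded, $k\alpha=\alpha+m$. Thus $k=1$ and $m=0$, and the deviations are bounded. This proves (1).

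The measure $h_*\mu$ is invariant under the rotation, so it is the Lebesgue measure. The function $h$ is constant on $W^s(x)\cap\C$ for each $x\in\C$, because the rotation is an isometry. Consequently each fiber of $h$ misses almost every stable manifold.

Apply Lemma \ref{l.strips} to the connected set $Z=h^{-1}(h(y))$. For almost every $y$, either $Z=\{y\}$, or $Z$ contains a non-degenerate arc of $W^s(y)$ starting at $y$. Theorem \ref{t.escape} excludes the second case. So the set of $t$ for which $h^{-1}(t)$ is a point has full Lebesgue measure. It is a $G_\delta$ set, hence residual. Every invariant measure on $\C$ projects to the Lebesgue measure, and is therefore determined by $h$. This proves (2).

For almost every $x$ we now have $W^s(x)\cap\C=\{x\}$. By Lemma \ref{l.cross}, the two components of $W^s(x)\setminus\{x\}$ lie in $\U^+$ and $\U^-$ respectively.

Finally, fix $s\in(0,1)$, and let $\sigma_1\ge\sigma_2$ be the singular values of $Df^N$. By Lemma \ref{l.exponents}, for large $N$ we have $\sigma_1\sigma_2^s\le\sigma_1^{1-s}b^{sN}<1$ on $\C$. By the theorem of Douady and Oesterl\'e \cite{DO}, this inequality implies $\dim_H\C\le1+s$. A non-degenerate continuum has dimension at least $1$, and (3) follows.
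\end{proof}

\section{Proofs of Theorems B and C}\label{s.BC}

The attractor $\Lambda$ is an annular continuum of zero area. By (T1), its circloid is $\C=\overline{\U^+(\Lambda)}\cap\overline{\U^-(\Lambda)}$.

\begin{proof}[Proof of Theorem B]
By Theorem \ref{t.known}(a), $\rho(\C,F)$ is a single irrational number, so Theorem A applies. Let $\nu$ be an ergodic measure of $f|_E$; it is carried by $\Lambda$. It suffices to show that $\nu(\C)=1$.

By Theorem \ref{t.escape} with $X=\Lambda$, both branches of almost every point leave $\Lambda$. Suppose that almost every stable manifold meets both $\U^+(\Lambda)$ and $\U^-(\Lambda)$. Then it meets $\C$, so almost every orbit converges to $\C$, and $\nu(\C)=1$.

By ergodicity and symmetry, it remains to exclude the case where almost every stable manifold misses $\U^-(\Lambda)$. For this we adapt the closing argument of Crovisier and Pujals \cite{CP}.

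By (S3), there is a compact set $P$ of positive measure with a $C^1$-continuous family of stable arcs through its points, each having both ends in $\U^+(\Lambda)$. Fix $y_0$ in the support of $\nu|_P$. Take a smooth closed annulus $E'\subset E$, with $\Lambda\subset\mathrm{int}(E')$, which omits the ends of the arc of $y_0$ and has boundary transverse to that arc. Replace $P$ by a small compact neighborhood of $y_0$ in $P$.

For $y\in P$, let $\ell_y$ be the piece of the stable arc in $E'$ which contains $y$. These chords are close to each other, and any two are equal or disjoint. Each has both ends on the upper boundary of $E'$, so it separates $E'$. Hence there is a topological rectangle $R=[0,1]^2$ in $E'$, with its horizontal sides in $\partial E'$, such that $\ell_y=\{u(y)\}\times[0,1]$ and $0<u(y)<1$. There is also a retraction $r:E'\to R$ sending the two pieces of $E'\setminus R$ into the left and right sides of $R$.

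Choose $n_0$ such that $f^n(E)\subset\mathrm{int}(E')$ for $n\ge n_0$. For such $n$, the arc $f^n(\ell_y)$ is disjoint from $\ell_y$, so it lies to its left or to its right. This side does not depend on $y\in P$. Otherwise the Poincar\'e--Miranda theorem gives a fixed point of $r\circ f^n$ between two of the chords, and this is a fixed point of $f^n$. Denote the side by $\mathrm{sgn}(n)$.

Call $n\ge n_0$ a \emph{return time} if some $y\in P$ has $f^n(y)\in P$. Writing $f^{(k+1)n}(y)=f^{kn}(f^n(y))$, we see by induction that $\mathrm{sgn}(kn)=\mathrm{sgn}(n)$ for all $k\ge1$. So any two return times $n,m$ satisfy
\[
\mathrm{sgn}(n)=\mathrm{sgn}(nm)=\mathrm{sgn}(m).
\]
Thus $u$ is strictly monotone along the successive returns of every $f^{n_0}$-orbit to $P$. This contradicts Poincar\'e recurrence.
\end{proof}

For Theorem C we need the following criterion, in the form recalled in \cite[Section 5]{PT}.

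\begin{thm}[{\cite[Theorem 3.14]{PPS}}]\label{t.pps}
Let $f$ be a homeomorphism of $\A$ isotopic to the identity, and let $E$ be a closed essential annulus with $f(E)\subset\mathrm{int}(E)$. Suppose that four periodic points with distinct rotation numbers are each accumulated by the forward iterates of both boundary curves of $E$. Then $f$ has rotational chaos.
\end{thm}

\begin{proof}[Proof of Theorem C]
The three possibilities for the interval $\rho(\C,F)$ are exhaustive and mutually exclusive. Every point of $\C$ lies in the boundary of both $\U^+(\Lambda)$ and $\U^-(\Lambda)$, so it is accumulated by the iterates of both boundary curves of $E$. The first case therefore follows from Theorems \ref{t.known}(a) and \ref{t.pps}. The second is Theorem \ref{t.known}(a), and the third is Theorem A.
\end{proof}

\section{Applications}\label{s.appl}

\subsection{Conditions implying chaos}
The criteria of \cite{PT} start from two periodic orbits with different rotation numbers. Theorem C gives criteria which start from a single rotation number.

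\begin{cor}
Let $f\in\diff$ be dissipative on $E$, with Birkhoff attractor $\C$, and suppose that $\rho(\C,F)$ contains an irrational number $\alpha$. Each of the following implies that $f$ has rotational chaos.
\begin{itemize}
\item $\C$ is indecomposable, or has Hausdorff dimension greater than $1$.
\item $\pr(F^n(z)-z)-n\alpha$ is unbounded for some $z\in\tilde\C$.
\item $f|_\C$ has two distinct invariant measures.
\end{itemize}
\end{cor}

\begin{proof}
The hypothesis on $\alpha$ excludes the second case of Theorem C. By Theorem A, each listed condition excludes the third.
\end{proof}

\subsection{Forced oscillators}
Consider the equation
\[
\ddot x+c\,\dot x=\varphi(t,x),\qquad c>0,
\]
where $\varphi$ is $C^2$ and $1$-periodic in both variables. After rescaling, this includes the damped driven pendulum and the Josephson junction. For large damping there is an attracting invariant circle, see Levi \cite{Le}.

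For every $c>0$, the period map is a $C^2$ diffeomorphism of $\A$ with Jacobian $e^{-c}$. It is dissipative on $\T^1\times[-R,R]$ whenever $R>\max|\varphi|/c$, and every orbit enters this annulus. So Theorem C applies, and Theorems A and B give the following.

\begin{cor}
For every $c>0$, exactly one of the following holds.
\begin{itemize}
\item Some solution satisfies $x(t+q)=x(t)+p$ for all $t$, with $p\in\Z$ and $q\in\N$.
\item There is an irrational $\alpha$ such that $x(t)/t\to\alpha$ as $t\to+\infty$ for every solution. The period map has a unique invariant probability, which is isomorphic to the rotation by $\alpha$. The solutions starting on the Birkhoff attractor satisfy $\sup_t|x(t)-\alpha t|<\infty$.
\end{itemize}
\end{cor}

\end{document}
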